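\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\B{\mathcal B}
\def\Er{\mathcal E}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Hole probabilities for Coulomb gases\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the second term of the hole probability for $\X_N$, the Coulomb gas of unit density in $\R^d$, $d\ge3$, at an arbitrary inverse temperature $\beta>0$. Let $U$ be a smooth open set with closure in the unit ball, let $\psi$ be its torsion function, and put $\gamma=\frac{d-2}{d-1}$ and $c_d=(d-2)|S^{d-1}|$. We prove that, uniformly in the number of particles $N\ge|B(0,r)|$,
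$$
\log\P[\X_N(rU)=0]=-\frac{\beta c_d}{2}\,r^{d+2}\int_U\psi+\beta\,\xi_d\,r^{d+\gamma}\int_{\partial U}|\nabla\psi|^{1+\gamma}+O\big(r^{d+\gamma-\frac12}\log r\big).
$$
Here $-\xi_d$ is the ground state energy of a flat layer of charges, and does not depend on $\beta$. For $d=3$ the error has exactly the stated order. The second term appears because the boundary of a large hole freezes at every temperature. Given the hole, the displaced particles approach a ground state in a layer of thickness $O(r^{-1}\log r)$, and an empty region with width of order $r^{\gamma/2}$ separates this layer from the rest of the gas. For $d=9$ and $d=25$ the layer converges locally to the $E_8$ lattice and to the Leech lattice, and $\xi_d$ is explicit.
\end{abstract}

\section*{Notation}
$
\begin{array}{ll}
n,\ s,\ \gamma & n=d-1,\quad s=d-2,\quad \gamma=s/n\\
g,\ c_d & g(x)=|x|^{-s},\quad -\Delta g=c_d\times(\mbox{unit mass at }0)\\
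B(x,t),\ B_t & \mbox{Open balls of radius $t$ with centres $x$ and $0$}\\
\X(\Omega) & \mbox{Number of points of $\X$ in $\Omega$}\\
|E| & \mbox{Volume of $E$, or its cardinality if $E$ is finite}\\
dS & \mbox{Surface measure}\\
t\mbox{-bump} & \mbox{A $C^2$ function $\phi$ supported in a ball of radius $t$, with $|\nabla^j\phi|\le t^{-j}$ for $j\le2$}\\
c,\ C & \mbox{Positive constants, depending only on $d,\beta,U$ unless otherwise stated}
\end{array}
$

\section{Introduction}
The Coulomb gas, also called the one-component plasma or jellium, consists of equal point charges in a uniform background of the opposite sign. In the plane, at inverse temperature $2$, it is the Ginibre ensemble of random matrix theory. In three dimensions it is the basic classical model of a dense plasma. Its long range repulsion makes large empty regions far less likely than they are for independent points.

For a point process $\X$ and an open set $\Omega$, the number $\P[\X(\Omega)=0]$ is the {\it hole probability} of $\Omega$. For a large hole one wants to know how small this probability is, and where the displaced points go. Both questions have been studied in detail in the plane. We take them up in dimension three and higher, where the answer is of a different kind: the displaced points freeze, whatever the temperature.

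\subsection{Basic notions and definitions}
\noindent{\bf The gas.} Fix $d\ge3$ and $\beta>0$. The process $\X_N$ has $N$ points in $\R^d$, with joint density proportional to
\begin{equation}\label{eq:density}
\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\frac{\beta c_d}{2d}\sum_{i=1}^N|x_i|^2\Big).
\end{equation}
Its equilibrium measure is Lebesgue measure on the ball $\Sigma=B_{T_N}$ of volume $N$.

\medskip\noindent{\bf The hole.} Throughout, $U$ is a nonempty open set with $C^3$ boundary and $\overline U\subset B_1$. Neither $U$ nor its complement has to be connected. The torsion function $\psi$ solves $-\Delta\psi=1$ in $U$ and vanishes on $U^c$. Put
$$
R_U=\frac{c_d}2\int_U\psi\,dx,\qquad S_U=\int_{\partial U}|\nabla\psi|^{1+\gamma}dS,\qquad \rho(p)=r|\nabla\psi(p/r)|\quad\mbox{for }p\in\partial(rU).
$$
Then $\rho\,dS$ is the balayage measure of Lebesgue measure on $rU$.

\medskip\noindent{\bf The energy of a flat layer.} For a stationary point process $\Y$ of intensity one in $\R^n$, define
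\begin{equation}\label{eq:W}
\begin{split}
\Theta_\Y(\alpha)&=\E\sum_{x\in\Y\cap[0,1)^n}\ \sum_{y\in\Y,\,y\ne x}e^{-\alpha|x-y|^2},\\
W(\Y)&=\frac1{2\Gamma(s/2)}\int_0^\infty\Big(\Theta_\Y(\alpha)-(\pi/\alpha)^{n/2}\Big)\alpha^{s/2-1}d\alpha .
\end{split}
\end{equation}
Since $\Gamma(s/2)g(x)=\int_0^\infty e^{-\alpha|x|^2}\alpha^{s/2-1}d\alpha$, this is the energy per point of $\Y$ on a uniformly charged hyperplane of $\R^d$. A periodic set, that is, a finite union of translates of a lattice, is made stationary by a uniform random shift. For a lattice $\Lambda$ of covolume one, $W(\Lambda)=\frac12\zeta_\Lambda(s)$, where $\zeta_\Lambda(z)$ is the analytic continuation of $\sum_{x\in\Lambda\setminus\{0\}}|x|^{-z}$. We set
$$
\xi_d=-\inf\{W(P)\;:\;P\subset\R^n\mbox{ is periodic with density one}\}.
$$
For periodic $P$, Poisson summation gives $\Theta_P(\alpha)-(\pi/\alpha)^{n/2}\ge-\min\{1,(\pi/\alpha)^{n/2}\}$. By Siegel's mean value theorem, $W$ has mean zero over lattices, and it is large for lattices with a very short vector. Hence
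\begin{equation}\label{eq:xi}
0<\xi_d\le\frac{\pi^{s/2}}{\Gamma(s/2)}\Big(1+\frac1s\Big).
\end{equation}

\subsection{A brief survey of hole probabilities}
\begin{itemize}
\item Adhikari and Reddy \cite{AR} found the limit of $r^{-4}\log\P[\X(rU)=0]$ for the Ginibre ensemble and a large class of planar sets $U$, in terms of the balayage measure. Adhikari \cite{thesis} extended this to Mittag-Leffler ensembles and to finite $\beta$-ensembles. Charlier \cite{Ch2} treated general potentials.

\item For circular holes in the plane and $\beta=2$, further terms were obtained by Forrester \cite{For} and Charlier \cite{Ch1}. For the Ginibre ensemble the second term has order $r^2\log r$. The points near the wall have a determinantal scaling limit \cite{ACC,CW}, and no gap separates them from the bulk. By contrast, Ghosh and Nishry \cite{GN} showed that a hole in the zeros of the Gaussian entire function is surrounded by a forbidden region.

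\item Jancovici, Lebowitz and Manificat \cite{JLM} used macroscopic electrostatics to predict the leading order for large charge deficits in a ball, in dimensions two and three. In all dimensions there is a large deviation principle at the macroscopic scale \cite{CGZ}, and there are bounds on charge deviations at smaller scales \cite{AS,Th1}. The next order expansions of the free energy in \cite{LS,AS} assume that the equilibrium measure has a bounded density. This fails in the presence of a hole.

\item For the Coulomb gas, concentration near ground states is known when $\beta\to\infty$ \cite{RS}. Petrache and Serfaty studied the ground states of Riesz gases in flat space \cite{PS1}, and deduced from \cite{CKMRV} that the $E_8$ and Leech lattices are minimizers \cite{PS2}. In the physics of electrolytes, the ions next to a strongly charged wall are predicted to form a two-dimensional Wigner crystal which overcharges the wall \cite{Shk,ST}.
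\end{itemize}

\subsection{Description of problems and proof techniques}
The analogue of the result of \cite{thesis} is that $\log\P[\X_N(rU)=0]\sim-\beta R_Ur^{d+2}$. This only says that about $r^d|U|$ particles are swept to the boundary. It suggests the following.

\medskip\noindent{\bf Question:} {\it For $d\ge3$, what is the next term of the hole probability, and how are the swept particles arranged?}

\medskip\noindent To our knowledge neither part was known for any $d\ge3$ or any $\beta$, even for a ball. In the three theorems below, $r$ is large and $N\ge|B_r|$ is arbitrary. No constant depends on $N$.

\begin{theorem}\label{thm:main}
For every $d\ge3$ and $\beta>0$,
$$
\log\P[\X_N(rU)=0]=-\beta R_U\,r^{d+2}+\beta\,\xi_d\,S_U\,r^{d+\gamma}+O\big(r^d\log r+r^{d-1+\frac{3\gamma}2}\log^3r\big).
$$
If $d=3$, the remainder lies between $-Cr^3\log r$ and $-cr^3\log r$.
\end{theorem}

Let $\hat\P$ be the law of $\X_N$ conditioned on $\X_N(rU)=0$.

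\begin{theorem}\label{thm:gap}
With $\hat\P$-probability at least $1-1/r$ the following hold.
\begin{enumerate}
\item No particle $x$ satisfies $Cr^{-1}\log r<\dist(x,rU)<c\,r^{\gamma/2}$.
\item The number of particles with $\dist(x,rU)\le Cr^{-1}\log r$ is $r^d|U|+O(r^{d-1+\gamma/2})$.
\item Every point of $\partial(rU)$ is within distance $Cr^{\gamma/2}$ of a particle $x$ with $\dist(x,rU)\ge r^{\gamma/2}$.
\end{enumerate}
\end{theorem}

To look inside the thin layer, choose $p\in\partial(rU)$ with density proportional to $\rho^{1+\gamma}$, independently of the gas. Choose $O$ uniformly among the orthogonal maps which send the tangent space at $p$ to $\R^n=\R^n\times\{0\}$. With $\X_N$ distributed according to $\hat\P$, put
$$
\Y_{r,N}=\rho(p)^{1/n}\,O(\X_N-p).
$$

\begin{theorem}\label{thm:freeze}
Let $\beta>0$ and $r\to\infty$.
\begin{enumerate}
\item The processes $\Y_{r,N}$ are tight. Every limit in distribution is a stationary process $\Y$ of intensity one in $\R^n$ with $W(\Y)=-\xi_d$.
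\item Let $d=9$ and $\Lambda=E_8$, or let $d=25$ and $\Lambda$ be the Leech lattice. Then $\xi_d=-\frac12\zeta_\Lambda(d-2)$, and $\Y_{r,N}$ converges in distribution to the image of $\Lambda$ under a uniform orthogonal map and a uniform shift.
\item The same holds for $d=3$ and the hexagonal lattice of covolume one, under the hypothesis that this lattice is universally optimal.
\end{enumerate}
\end{theorem}

The hypothesis in the last part was conjectured by Cohn and Kumar \cite{CK}. We use it nowhere else.

\begin{example}
For a ball in $\R^3$, Theorem \ref{thm:main} gives, for $N\ge 2|B_r|$,
$$
\log\P[\X_N(B_r)=0]=-\frac{8\pi^2\beta}{45}\,r^5+\frac{4\pi\beta\,\xi_3}{3\sqrt3}\,r^{7/2}+O(r^3\log r).
$$
The Madelung constant of the hexagonal lattice \cite{BM} and \eqref{eq:xi} show, without any hypothesis, that $1.9605\le\xi_3\le2$. The forbidden region has width of order $r^{1/4}$. In dimension nine, $\xi_9=-\frac{15}{\sqrt2}\zeta(\frac72)\zeta(\frac12)=17.45\ldots$, where $\zeta$ is the Riemann zeta function.
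\end{example}

\begin{remark}
The intensity of $\X_N$ is bounded uniformly in $N$ \cite{Th2}. So the processes $\X_N$ are tight, and a limit point $\X_\infty$ almost surely has no point on $\partial(rU)$. Hole probabilities and conditional laws then converge along the same subsequence. Hence the theorems also hold for every infinite gas $\X_\infty$.
\end{remark}

The exponents have a simple origin. The balayage measure has density of order $r$, so the swept particles are at distance $r^{-1/n}$ from each other. Neighbours then interact with energy $r^\gamma$, and the layer has effective inverse temperature $\beta r^\gamma$. In the plane the interaction is invariant under scaling, up to a constant, and no cooling takes place.

The proof rests on a bound $O(r^\gamma)$ for the oscillation of the electric potential, valid under $\hat\P$ and uniform in $N$. We obtain it from the maximum principle and the fact that each particle nearly minimizes the potential of the others. The bound yields the forbidden region. It also lets us exchange the layer for a gas filling the hole, and conversely, while the distant particles stay fixed. What remains is to compare a curved layer with flat ones.

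Several ingredients come from earlier work. The moment identity in Step 1 of Lemma \ref{lem:potential} is a local form of one used by Ameur \cite{Am}. The separation argument goes back to Lieb (see \cite{RS}), and Thoma \cite{Th1,Th2} developed related mean value arguments at positive temperature. Smearing of charges is Onsager's device, as used in \cite{LN}. Randomly shifted crystals are used as trial states in \cite{LLS}. The passage from Gaussian energies to jellium is the idea of \cite{PS2}, and the identification of a lattice from its distances follows \cite{CE}.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{sec:eq} extracts the leading term by balayage.
\item Section \ref{sec:gap} bounds the potential and proves Theorem \ref{thm:gap}.
\item Section \ref{sec:flat} estimates the energies of flat layers.
\item Section \ref{sec:hole} gives upper and lower bounds for the hole probability.
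\item Section \ref{sec:freeze} proves Theorem \ref{thm:freeze} and then Theorem \ref{thm:main}.
\end{itemize}

\section{Equilibrium measures}\label{sec:eq}
\subsection{Preliminaries}
We identify a configuration with its counting measure, and a function with the measure having that density. For signed measures $\kappa,\kappa'$ and an even kernel $k$, write
$$
\ip{\kappa}{\kappa'}_k=\frac12\iint_{x\ne y}k(x-y)\,d\kappa(x)\,d\kappa'(y),\qquad F(\kappa)=\ip\kappa\kappa_g .
$$
Recall that $F(f)\ge0$ for bounded compactly supported $f$.

Fix a smooth radial probability density $\theta$ supported in $B_1\subset\R^d$, and let $\theta_t=t^{-d}\theta(\cdot/t)$. By Newton's theorem, $g-g*\theta_t$ is nonnegative and vanishes outside $B_t$. Its integral is a constant times $t^2$. Put
$$
g_t=g-g*\theta_t*\theta_t,\qquad k_t=t\,\partial_tg_t .
$$
Then $g_t=t^{-s}g_1(\cdot/t)$ is radially nonincreasing and vanishes outside $B_{2t}$. It satisfies $0\le g_t\le g$ and $|\nabla g_t|\le|\nabla g|$. The kernel $k_t=t^{-s}k_1(\cdot/t)$ is smooth and vanishes outside $B_{2t}$.

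\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Let $X'\subset X$ be finite configurations and let $f$ be bounded with compact support. Replacing $X'$ by $X'*\theta_t$ increases $F(X+f)$ by at most $C|X'|(t^{-s}+t^2\|f\|_\infty)$. In particular $F(X+f)\ge-C(1+\|f\|_\infty)|X|$.
\item Let $0\le\nu\le A\one_D$ have integer mass $m$, where $D$ is bounded. Let $\kappa$ be a finite configuration plus a compactly supported signed measure whose variation has bounded potential. Then
$$
\frac1{m!}\int_{D^m}e^{-\beta F(\kappa+X')}dX'\ge A^{-m}e^{-\beta F(\kappa+\nu)}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Smearing does not increase the interaction between two particles. For each smeared particle it creates a self energy $Ct^{-s}$, and changes the interaction with $f$ by at most $Ct^2\|f\|_\infty$. The lower bound follows on taking $X'=X$ and $t=1$.

For the second part we may assume $m\ge1$. If $X'$ consists of $m$ independent points with law $\nu/m$, then $\E F(\kappa+X')=F(\kappa+\nu)-F(\nu)/m\le F(\kappa+\nu)$. Now use Jensen's inequality and $m^m\ge m!$.
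\end{proof}

\subsection{The balayage measure}
From now on $\Omega=rU$, and $\delta$ is the signed distance to $\partial\Omega$, positive outside $\Omega$. It is $C^2$ on $\{|\delta|<cr\}$, where $|\nabla^2\delta|\le C/r$. This set lies in $B_r\subset\Sigma$. We use the scales
\begin{equation}\label{eq:scales}
a=r^{-1/n},\qquad w=r^{\gamma/2},\qquad \Er=r^nw^3=r^{d-1+\frac{3\gamma}2},\qquad I=\int_{\partial\Omega}\rho^{1+\gamma}dS=S_Ur^{d+\gamma}.
\end{equation}
Note that $w^2=ra=a^{-s}$, that $w/a=r/w$, and that $\Er$ is comparable to $Iw/r$.

Let $\omega=\rho\,dS$. Hopf's lemma and the Schauder estimates show that $cr\le\rho\le Cr$, and that $\rho$ is $C^1$ with gradient at most $C$. In particular
\begin{equation}\label{eq:growth}
\omega(B(x,t))\le Crt^n,\qquad\int_{B(x,t)}g(x-y)\,d\omega(y)\le Crt .
\end{equation}
With $\psi_r=r^2\psi(\cdot/r)$ we have $g*(\one_\Omega-\omega)=c_d\psi_r$, and $\omega$ has mass $|\Omega|$. The equilibrium measures without and with the hole are
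$$
\mu=\one_\Sigma,\qquad\hat\mu=\one_{\Sigma\setminus\Omega}+\omega .
$$

The function $\frac{c_d}{2d}|x|^2+g*\mu$ is constant on $\Sigma$. Subtract this constant, call the result $V$, and put $d\lambda=e^{-\beta V}dx$. Then $V\ge0$, and $V\ge c|x|^2$ for $|x|\ge2T_N$. So $\lambda$ is Lebesgue measure on $\Sigma$ and has total mass at most $CN$. Let $\Pi=\sum_m\lambda^{\otimes m}/m!$, a measure on finite configurations. The law \eqref{eq:density} is proportional to $e^{-\beta F(X-\mu)}d\Pi(X)$ on $\{|X|=N\}$.

If $X(\Omega)=0$, then $\psi_r$ vanishes on the support of $X-\hat\mu$. Expanding the energy gives $F(X-\mu)=F(X-\hat\mu)+\frac{c_d}2\int\psi_r$. Therefore
\begin{equation}\label{eq:split}
\P[\X_N(\Omega)=0]=e^{-\beta R_Ur^{d+2}}\,\frac{\hat K}{K},
\end{equation}
where
$$
K=\int_{|X|=N}e^{-\beta F(X-\mu)}d\Pi(X),\qquad\hat K=\int_{|X|=N,\ X(\Omega)=0}e^{-\beta F(X-\hat\mu)}d\Pi(X).
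$$

\section{The forbidden region}\label{sec:gap}
In this section we prove Theorem \ref{thm:gap}. Let $(\mu_*,\lambda_*,\P_*)$ stand for either $(\mu,\lambda,\P)$ or $(\hat\mu,\lambda\one_{\Omega^c},\hat\P)$. For a configuration $X$ and a particle $x\in X$, put
$$
h=g*(X-\mu_*),\qquad h^x=g*\big((X\setminus\{x\})-\mu_*\big).
$$

\begin{lemma}\label{lem:potential}
With $\P_*$-probability at least $1-1/r$ the following hold.
\begin{enumerate}
\item There is a function $v$, differing from $h$ by a constant, such that $v\ge0$ on $B_{2r}$ and $\int_{B(z,t)}v\le Cw^2t^d$ whenever $t\ge a$ and $B(z,t)\subset B_{2r}$.
\item Every particle $x\in B_{2r}$ satisfies $h^x(x)\le\inf_{B_{2r}}h^x+C\log r$.
\end{enumerate}
\end{lemma}

We call such a configuration {\it good} for $\mu_*$. Since $-\Delta v=c_d(X-\mu_*)$, a good configuration satisfies
\begin{equation}\label{eq:disc}
\Big|\int\phi\,d(X-\mu_*)\Big|\le Cw^2t^s
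\end{equation}
for every $t$-bump $\phi$ supported in a ball $B(z,t)\subset B_{2r}$ with $t\ge a$. We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $X$ be good for $\hat\mu$, and let $x$ be a particle with $\delta(x)\le w$. Put $v^x=h^x-\inf_{B_{2r}}h^x$. Then $v^x\ge0$ on $B_{2r}$ and $v^x(x)\le C\log r$.

Let $y\in B_r$ be another particle. The function $v^x-g(\cdot-y)+a^{-s}+g*(\hat\mu\one_{B(y,a)})$ is superharmonic in $B(y,a)$ and nonnegative on its boundary. By the minimum principle and \eqref{eq:growth}, $v^x\ge g(\cdot-y)-Cw^2$ in this ball. Hence there is $c_1>0$ such that
\begin{equation}\label{eq:peak}
v^x\ge w^2\ \mbox{ on }B(y,c_1a),\qquad\mbox{and consequently }|x-y|\ge c_1a .
\end{equation}
Let $G$ be the union of these balls over $y\ne x$.

Apply \eqref{eq:disc} to a bump centred at $p\in\partial\Omega$ with $t=Ja$. It shows that $B(p,Ja)$ contains at least $cJ^n-CJ^{n-1}$ particles. Fix $J$ so large that this number is at least two.

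Suppose $\delta(x)>0$, and let $D=B(x,t)\setminus\overline\Omega$ with $t=C(\delta(x)+a)$. We claim that Brownian motion from $x$ hits $G$ before leaving $D$ with probability at least $c\min\{1,\delta(x)/a\}$. First, it reaches the surface $\{\delta=a\}$ with at least this probability:
\begin{itemize}
\item If $\delta(x)\ge a$, then $\Omega$ covers a fixed fraction of the sphere $\partial B(x,3\delta(x))$. A path which leaves this ball through $\Omega$ has met $\{\delta=a\}$ before $\overline\Omega$.
\item If $\delta(x)<a$, take the ball of radius $2a$ outside $\Omega$ which touches $\partial\Omega$ at the point nearest to $x$. With probability at least $c\delta(x)/a$ the path hits the concentric ball of radius $a$ before leaving the larger ball. On the smaller ball $\delta\ge a$.
\end{itemize}
Next, a point of $\{\delta=a\}$ is within distance $(J+1)a$ of a particle $y\ne x$. The ball $B(y,c_1a)$ contains a ball of radius $c_1a/4$ on which $\delta\ge c_1a/4$. As $\partial\Omega$ is almost flat at scale $a$, a tube of radius $ca$ outside $\overline\Omega$ joins the point to this ball. The path follows the tube with probability at least $c$. This proves the claim.

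The function $v^x+\frac{c_d}{2d}(t^2-|\cdot-x|^2)$ is nonnegative and superharmonic in $D$, and is at least $w^2$ on $G\cap D$. By optional stopping,
$$
C\log r+C(\delta(x)+a)^2\ge cw^2\min\{1,\delta(x)/a\}.
$$
If $\delta(x)\ge a$, this gives $\delta(x)\ge cw$. If $\delta(x)<a$, it gives $\delta(x)\le Caw^{-2}\log r=Cr^{-1}\log r$. This is the first assertion.

For the second, take a smooth function of $\delta/w$ which equals one near $\partial\Omega$ and vanishes for $|\delta|\ge cw/2$. It is a sum of $O((r/w)^n)$ bounded multiples of $w$-bumps. Its integral against $\hat\mu$ is $|\Omega|+O(r^nw)$, and by \eqref{eq:disc} so is its integral against $X$. For the third, \eqref{eq:disc} shows that every ball of radius $Cw$ in $B_r\setminus\Omega$ contains a particle. Apply this to a ball at distance $w$ from the given boundary point, centred on the normal through that point.
\end{proof}

We now prove the lemma.

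\begin{proof}[Proof of Lemma \ref{lem:potential}]
Let $A_tu(y)$ be the mean of $u$ over $B(y,t)$. By Newton's theorem and \eqref{eq:growth},
\begin{equation}\label{eq:mean}
A_th^x(y)\le h^x(y)+C(rt+t^2),
\end{equation}
and the term $rt$ can be dropped if $B(y,t)$ does not meet $\partial\Omega$.

Consider the radii $T=2r,16r,128r,\ldots$, up to the first one $T_*$ with $5T_*\ge T_N$. For $T<T_*$ put $D=B_{4T}\subset\Sigma$ and $D'=\overline{B}_{3T}$. For $T=T_*$ put $D=D'=\R^d$. In both cases $\lambda_*(D)\le CT^d$. Let $m_T=\inf_{D'}h$ and $b=b_T=(w^2+\log T)^{1/2}$.

\medskip\noindent{\bf Step 1: The event.} Given the other particles, and given that it lies in $D$, a particle $x$ has law proportional to $e^{-\beta h^x}\lambda_*$ on $D$. The number $X(D)$ is fixed by this conditioning. Therefore the random variable
$$
\frac1{X(D)}\sum_{x\in X\cap D}e^{\beta h^x(x)}\int_De^{-\beta h^x}d\lambda_*,
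$$
taken to be zero if $X(D)=0$, has mean at most $\lambda_*(D)$. With probability at least $1-\sum T^{-1}\ge1-1/r$, it is at most $CT^{d+1}$ for every $T$. On this event we show, by downward induction on $T$, that
\begin{equation}\label{eq:claim}
A_a(h-m_T)\le C_0b_T^2\quad\mbox{on }B_T .
\end{equation}
The constant $C_0$ is fixed in Step 4. The constants $C,C_1,C_2$ do not depend on it, provided $r$ is large in terms of $C_0$.

If $T<T_*$, then \eqref{eq:claim} for $8T$ gives, as in \eqref{eq:disc},
\begin{equation}\label{eq:disc2}
\Big|\int\phi\,d(X-\mu_*)\Big|\le CC_0b^2t^s
\end{equation}
for $t$-bumps in $B_{8T}$ with $t\ge a$. In particular $X(D)\le CT^d$. This last bound is trivial for $T=T_*$.

\medskip\noindent{\bf Step 2: Each particle is nearly optimal.} Let $x\in X\cap D$. The function $h^x$ is lower semicontinuous, and superharmonic off $\supp\mu_*$. Near infinity it is negative and tends to zero. So its infimum over $D'$ is attained at a point $z\in\supp\mu_*$.

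The set $B(z,1/T)\cap\supp\mu_*$ has volume at least $cT^{-d}$, and $\lambda_*$ is Lebesgue measure on it. Either this set is the whole ball, or the ball lies in $D'$, where $h^x\ge h^x(z)$. In both cases \eqref{eq:mean} shows that the mean of $h^x-h^x(z)$ over the set is at most $C$. By Jensen's inequality, $\int_De^{-\beta h^x}d\lambda_*\ge cT^{-d}e^{-\beta h^x(z)}$. Together with Step 1 this gives
\begin{equation}\label{eq:fekete}
h^x(x)\le\inf_{D'}h^x+C\log T\le m_T+C\log T .
\end{equation}

\medskip\noindent{\bf Step 3: A subharmonic function.} Put $v=h-m_T$, so that $v\ge0$ on $D'$. By \eqref{eq:mean} and \eqref{eq:fekete}, every particle $x\in D$ satisfies
\begin{equation}\label{eq:near}
A_tv(x)\le C(\log T+rt+t^2+t^{-s}),
\end{equation}
again without $rt$ if $B(x,t)$ misses $\partial\Omega$. Take $t=3a$. If $B(x,3a)\subset D'$, then positivity of $v$ gives $A_av\le C_1b^2$ on $B(x,2a)$. The continuous function $A_av$ is subharmonic at distance more than $a$ from the particles. Hence
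$$
u=(A_av-C_1b^2)_+
$$
is subharmonic in $B_{5T/2}$ if $T<T_*$, and in $\R^d$ if $T=T_*$.

Suppose $T=T_*$. The total charge of $X-\mu_*$ is zero, so $u(y)=u(\infty)+O(|y|^{1-d})$. A nonzero Riesz measure would make the spherical means of $u(\infty)-u$ at least a positive multiple of $|y|^{2-d}$ for large $|y|$. So $u$ is harmonic and bounded, hence constant. It vanishes near the particles, so $u=0$. This proves \eqref{eq:claim} for $T_*$, if $C_0\ge C_1$.

\medskip\noindent{\bf Step 4: The induction step.} Suppose $T<T_*$. For a particle with $T/2\le|x|\le2T$, the ball $B(x,3b)$ misses $\partial\Omega$. So \eqref{eq:near} gives $A_{3b}v(x)\le Cb^2$. On $B(x,b)$ we then have $u\le A_bu\le A_bA_av\le C_2b^2$. Thus the subharmonic function $u'=(u-C_2b^2)_+$ vanishes on $B(x,b)$. Fix $C_0=C_1+C_2+1$.

By \eqref{eq:disc2} there is $J$, depending on $C_0$, such that every ball $B(y,Jb)$ with $T\le|y|\le3T/2$ contains a particle. Apply the mean value inequality on $B(y,(J+1)b)$, and then the maximum principle. We get
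$$
\sup_{B_t}u'\le\big(1-(J+1)^{-d}\big)\sup_{B_{t+(J+1)b}}u',\qquad T\le t\le3T/2 .
$$
Since $m_{8T}\le m_T$, the induction hypothesis gives $u'\le2C_0b^2$ on $B_{2T}$. Also $T/b\to\infty$ as $r\to\infty$, uniformly in $T\ge2r$. Iterating, we find $u'\le b^2$ on $B_T$. This is \eqref{eq:claim}.

Finally take $T=2r$. Covering $B(z,t)$ by balls of radius $a$ gives the first assertion, and \eqref{eq:fekete} gives the second.
\end{proof}

\section{Energies of flat layers}\label{sec:flat}
In this section all measures, balls and bumps are in $\R^n$, and the kernels $g,g_t,k_t$ are restricted to $\R^n$. We consider measures $\sigma=Y-f$, where $Y$ is a configuration and $f$ is a function.

We say that $\sigma$ is {\it $M$-balanced in $E$} if $|\int\phi\,d\sigma|\le Mt^{n-1}$ for all $t\ge1$ and all $t$-bumps $\phi$ supported in $E$. It is {\it $M$-regular in $E$} if, in addition, $|f|\le M$ and the points of $Y$ are at mutual distance at least $1/M$. We omit $E$ when $E=\R^n$. A stationary process $\Y$ is {\it regular} if, for some $M$, the measure $\Y-1$ is almost surely $M$-regular. Such a process has density one almost surely. A periodic set of density one is regular, since each period is neutral and so contributes $O(1/t)$ to the integral of a $t$-bump.

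Let $\ell$ be large and put $\eps_\ell=\ell^{n-1}\log^3\ell$. We write $\sigma\in\B_\ell$ if $Y$ is $c$-separated, $|f|\le C$, and $\sigma$ is $(C\log\ell)$-balanced. In this section the constants in a conclusion depend only on $d$ and on the constants in the hypotheses.

\begin{theorem}\label{thm:flat}
\begin{enumerate}
\item If $\Y$ is a regular stationary process and $E\subset B_{4\ell}$ is convex, then $\E F((\Y-1)\one_E)=W(\Y)|E|+O(\eps_\ell)$.
\item Let $Q$ be a cube of side $\ell/\sqrt n$ centred at $0$. If $(Y-1)\one_Q\in\B_\ell$, then $F((Y-1)\one_Q)\ge-\xi_d|Q|-C\eps_\ell$.
\end{enumerate}
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{lem:cut}
Let $E\subset B_{4\ell}$ be convex.
\begin{enumerate}
\item If $\sigma$ is $C$-regular in $E$, then $\sigma\one_E\in\B_\ell$.
\item If $\sigma\in\B_\ell$, then $\int_{B(z,1)}|g_\ell*\sigma|\le C\log^2\ell$ for every $z$.
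\item Let $\sigma_1,\sigma_2\in\B_\ell$ be carried by $E$ and $E^c$, with all their atoms $c$-separated. Then $\ip{\sigma_1}{\sigma_1+\sigma_2}_{g_\ell}=F(\sigma_1)+O(\eps_\ell)$.
\item If $\sigma_1\in\B_\ell$ is carried by $E$ and $|f'|\le C\ell^{-1}(\log\ell)\one_E$, then $\sigma_1+f'\in\B_\ell$ and $F(\sigma_1+f')=F(\sigma_1)+O(\eps_\ell)$.
\end{enumerate}
\end{lemma}

For a regular stationary process $\Y$ and a rapidly decaying even kernel $k$, put
$$
W_\Y[k]=\frac12\Big(\E\sum_{x\in\Y\cap[0,1)^n}\ \sum_{y\in\Y,\,y\ne x}k(x-y)-\int_{\R^n}k\Big).
$$
With $\sigma=\Y-1$, stationarity gives, for bounded compactly supported $\phi$,
\begin{equation}\label{eq:stat}
\E\ip{\phi\sigma}{\sigma}_k=W_\Y[k]\int\phi .
\end{equation}

\begin{lemma}\label{lem:tail}
Let $\Y$ be a regular stationary process such that $\Y-1$ is almost surely $M$-balanced, where $M\ge1$. Then the integral in \eqref{eq:W} converges absolutely, and $|W_\Y[g_t]-W(\Y)|\le CM^2/t$ for $t\ge1$. Here $C$ depends only on $d$.
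\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
For the first part let $\sigma=\Y-1$. By Lemma \ref{lem:cut}, $F(\sigma\one_E)=\ip{\sigma\one_E}{\sigma}_{g_\ell}+O(\eps_\ell)$. Take expectations, and use \eqref{eq:stat} and Lemma \ref{lem:tail}.

For the second part let $Q^+$ be the concentric cube whose side is larger by one. Let $P$ be the periodic extension of $Y\cap Q$ with period cell $Q^+$. It is $c$-separated, and has density $\varrho=1+O(\ell^{-1}\log\ell)$. Put $\tau=P-\varrho$. Then $\tau\one_{Q^+}$ is neutral and belongs to $\B_\ell$.

We check that $\tau\in\B_\ell$. A $t$-bump with $t\le\ell$ meets a bounded number of cells. A $t$-bump with $t>\ell$ meets $O((t/\ell)^n)$ cells. On each of them we may subtract its value at the centre, so the cell contributes $O((\ell/t)\ell^{n-1}\log\ell)$. The total is $O(t^{n-1}\log\ell)$, as required.

Use part 2 of Lemma \ref{lem:cut} to discard $Q^+\setminus Q$, and then use parts 3 and 4. This gives
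$$
\ip{\tau\one_{Q^+}}{\tau}_{g_\ell}=F((Y-1)\one_Q)+O(\eps_\ell).
$$
The set $P'=\varrho^{1/n}P$ has density one. By scaling, the left side equals $|Q^+|\varrho^{1+\gamma}W_{P'}[g_{\varrho^{1/n}\ell}]$. By Lemma \ref{lem:tail}, this is at least $|Q^+|\varrho^{1+\gamma}(-\xi_d-C\ell^{-1}\log^2\ell)\ge-\xi_d|Q|-C\eps_\ell$.
\end{proof}

Both lemmas rest on the following observation. If $\sigma'$ is $M'$-balanced and $t\ge1$, then $|\nabla^j(k_t*\sigma')|\le CM't^{-j}$ for $j\le2$, because $s=n-1$. Suppose also that $\sigma$ is $M$-balanced, and that $J$ balls of radius $t$ cover $\supp\sigma\cap\supp(k_t*\sigma')$. A partition of unity then gives
\begin{equation}\label{eq:bilinear}
\Big|\int k_t*\sigma'\,d\sigma\Big|\le CMM'Jt^{n-1}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
By convexity, the $t'$-neighbourhood of $\partial E$ has volume at most $Ct't^{n-1}$ inside any ball of radius $t\ge t'$.

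1. It suffices to consider a $t$-bump $\phi$ with $t\le8\ell$. Multiply it by a Whitney partition of unity of the interior of $E$. For each dyadic size $t'\in[1,t]$ there are $O((t/t')^{n-1})$ nonzero pieces, and each contributes $O(t'^{\,n-1})$. There are $O(1)$ nonzero pieces of size larger than $t$, and each contributes $O(t^{n-1})$. The rest is supported within distance $C$ of $\partial E$, on a set of $|\sigma|$-measure $O(t^{n-1})$. The total is $O(t^{n-1}\log\ell)$.

2. Write $g_\ell=g_1+\int_1^\ell k_t\,dt/t$. The kernel $g_1$ is integrable on $\R^n$ and has compact support, and $|k_t*\sigma|\le C\log\ell$.

3. Use the same decomposition in $\ip{\sigma_1}{\sigma_2}_{g_\ell}$. The kernel $g_1$ contributes $O(\ell^{n-1})$. For $k_t$ only points within $2t$ of $\partial E$ matter, so \eqref{eq:bilinear} applies with $J=C(\ell/t)^{n-1}$. Hence $\ip{\sigma_1}{\sigma_2}_{g_\ell}=O(\eps_\ell)$. The kernel $g-g_\ell$ has size $\ell^{-s}$ and is smooth at scale $\ell$. Using balance in each variable and removing the diagonal, we get
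$$
\ip{\sigma_1}{\sigma_1}_{g-g_\ell}=O\big(\ell^{-s}(\ell^{2n-2}\log^2\ell+\ell^n)\big)=O(\eps_\ell).
$$

4. Clearly $f'$ is $(C\log\ell)$-balanced. By part 3 with $\sigma_2=0$, we may replace $g$ by $g_\ell$ in both energies. Their difference is then $\int f'\,g_\ell*(\sigma_1+f'/2)$, which is $O(\eps_\ell)$ by part 2.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Let $k$ be an even Schwartz function and put $k^t=t^{-s}k(\cdot/t)$. Splitting $k^t$ into bumps gives $|\nabla^j(k^t*\sigma)|\le C_kMt^{-j}$ for $j\le2$. Use \eqref{eq:stat} with a $t$-bump of integral $ct^n$. The diagonal contributes $O(t^{-s})$, and $s\ge1$. So
\begin{equation}\label{eq:schwartz}
|W_\Y[k^t]|\le C_kM^2/t,\qquad t\ge1 .
\end{equation}
With $k=k_1$, this shows that $W_\Y[g_t]$ converges as $t\to\infty$, at the stated rate. With $k=e^{-|x|^2}$, it shows that \eqref{eq:W} converges absolutely near $\alpha=0$. Convergence at infinity follows from separation and $s<n$.

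Finally, the part of \eqref{eq:W} with $\alpha>t^{-2}$ is $W_\Y[t^{-s}\tilde g(\cdot/t)]$, where
$$
\tilde g(x)=\frac1{\Gamma(s/2)}\int_1^\infty e^{-\alpha|x|^2}\alpha^{s/2-1}d\alpha .
$$
Since $\tilde g-g_1$ is a Schwartz function, \eqref{eq:schwartz} identifies the limit of $W_\Y[g_t]$ with $W(\Y)$.
\end{proof}

\section{Hole probabilities for $\X_N$}\label{sec:hole}
In this section we estimate the ratio $\hat K/K$ in \eqref{eq:split}.

\subsection{Upper bounds}
Let $X$ be good for $\hat\mu$. By the proof of Theorem \ref{thm:gap}, we can fix $\delta_0=Cr^{-1}\log r$ and $q=cw$ so that $X=Y+Z$, with $Y\subset\{0\le\delta\le\delta_0\}$ and $Z\subset\{\delta>10q\}$. Let $\bar y$ be the point of $\partial\Omega$ nearest to $y$, and put
$$
\bar Y=\{\bar y:y\in Y\},\qquad\sigma=Y-\omega,\qquad\bar\sigma=\bar Y-\omega,\qquad H(X)=\ip{\bar\sigma}{\bar\sigma}_{g_q}.
$$
Thus $H(X)$ is the short range energy of the layer. By \eqref{eq:peak}, and since $\delta_0/a\to0$, the set $\bar Y$ is $ca$-separated.

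\begin{theorem}\label{thm:upper}
For every real $H_0$,
\begin{equation}\label{eq:upper}
\frac{\hat K}{K}\ \hat\P[X\mbox{ is good and }H(X)\ge H_0]\le\exp\big(-\beta H_0+C\Er-|U|r^d\log r\big).
\end{equation}
Moreover, $\log(\hat K/K)\le\beta\xi_dI+C\Er\log^3r-|U|r^d\log r$.
\end{theorem}

We need two lemmas about configurations that are good for $\hat\mu$.

\begin{lemma}\label{lem:fill}
There is a function $\nu$ with $0\le\nu\le2\one_\Omega$ and $\int\nu=|Y|$ such that
$$
F(X-\hat\mu)\ge F(Z+\nu-\mu)+H(X)-C(\Er+r^d).
$$
\end{lemma}

\begin{lemma}\label{lem:layer}
We have $H(X)\ge-\xi_dI-C\Er\log^3r$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For $Z\subset\Omega^c$ and $m=N-|Z|$, put $\Phi(Z)=\frac1{m!}\int_{\Omega^m}e^{-\beta F(Z+X'-\mu)}dX'$. Then $\int\Phi\,d\Pi\le K$. On the event in \eqref{eq:upper}, Lemmas \ref{lem:fill} and \ref{lem:basic} give
$$
e^{-\beta F(X-\hat\mu)}\le e^{-\beta H_0+C(\Er+r^d)}\,\Phi(Z).
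$$
We integrate first over $Y$ and then over $Z$. Here $m=(1+o(1))|U|r^d$, and $\{0\le\delta\le\delta_0\}$ has volume at most $Cr^{d-2}\log r$. So the integral over $Y$ contributes at most
$$
(Cr^{d-2}\log r)^m/m!\le\exp\big(-(2-o(1))|U|r^d\log r\big).
$$
This proves \eqref{eq:upper}. For the last assertion, take for $H_0$ the bound in Lemma \ref{lem:layer}. The probability in \eqref{eq:upper} is then at least $1/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fill}]
{\bf Step 1: Smearing the layer.} Let $\sigma'=\sigma*\theta_q$ and $u=g*(\sigma-\sigma')$. Both vanish outside $\{|\delta|\le2q\}$. On $\{|\delta|\le3q\}$ we have $\sigma=X-\hat\mu+\one_{\Omega^c}$. Hence, on $\{|\delta|\le2q\}$,
$$
\sigma'=(X-\hat\mu)*\theta_q+\one_{\Omega^c}*\theta_q,\qquad u=v-v*\theta_q+(g-g*\theta_q)*\one_{\Omega^c}.
$$
By \eqref{eq:disc} and Lemma \ref{lem:potential}, $|\sigma'|\le C$ and $\int|u|\le C\Er$.

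Put $\kappa=Z+\sigma'-\one_{\Sigma\setminus\Omega}$. As $u$ vanishes on $Z$,
$$
F(X-\hat\mu)-F(\kappa)=F(\sigma)-F(\sigma')-\int_{\Omega^c}u=\ip\sigma\sigma_{g_q}+O(|Y|q^{-s}+\Er).
$$

\medskip\noindent{\bf Step 2: Moving it into the hole.} Let $b=Jq$ with $J\ge3$. Let $\sigma''$ be the average, over $t\in[b,2b]$, of the image of $\sigma'$ under $x\mapsto x-t\nabla\delta(x)$. It is carried by $\{-3b\le\delta<0\}$. In normal coordinates one sees that $|\sigma''|\le Cq/b$. Fix $J$ so that $|\sigma''|\le1$, and put $\nu=\one_\Omega+\sigma''$. Then $\nu$ has mass $|Y|$, and $Z+\nu-\mu=\kappa+\tau$ with $\tau=\sigma''-\sigma'$.

Integration along the normals gives, for $\phi\in C^1$,
$$
\Big|\int\phi\,d\tau\Big|\le Cq\int_{|\delta|\le3b}|\nabla\phi|\le C\Er^{1/2}\|\nabla\phi\|_{L^2}.
$$
The choice $\phi=g*\tau$ yields $F(\tau)\le C\Er$. Since $\tau$ is neutral and bounded, $\int g*\kappa\,d\tau=\int(v-u)\,d\tau=O(\Er)$. Hence $F(Z+\nu-\mu)=F(\kappa)+O(\Er)$.

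\medskip\noindent{\bf Step 3: Projecting to the boundary.} It remains to show that $\ip\sigma\sigma_{g_q}\ge H(X)-Cr^d$. For $z,z'\in\partial\Omega$ we have $|(z-z')\cdot\nabla\delta(z)|\le C|z-z'|^2/r$. So for $y,y'\in\{0\le\delta\le\delta_0\}$,
$$
|y-y'|^2=|\bar y-\bar y'|^2\big(1+O(\delta_0/r)\big)+\eta,\qquad0\le\eta\le4\delta_0^2 .
$$
By separation and $|\nabla g_q|\le|\nabla g|$, projecting changes the interaction of one particle with all the others by $O(q\delta_0+\delta_0^2a^{-d})$. This is $o(1)$, because $a^{-d}\le r^{3/2}$. Since $g_q$ is nonincreasing and $\eta\ge0$, we also get from \eqref{eq:growth} that $g_q*\omega(y)\le g_q*\omega(\bar y)+Cq\delta_0$. The term $g_q*\omega(y)$ enters the energy with a minus sign. Summing over the $O(r^d)$ particles completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:layer}]
{\bf Step 1: The layer is regular in charts.} For $a\le t\le q$ and every $t$-bump $\phi$ in $\R^d$,
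\begin{equation}\label{eq:wallbal}
\Big|\int\phi\,d\bar\sigma\Big|\le Cw^2t^s=C(t/a)^{n-1}.
\end{equation}
Indeed, if the support of $\phi$ meets $\partial\Omega$, it misses $Z$, and we can use \eqref{eq:disc}. The background $\one_{\Omega^c}$ contributes $O(t^d)$. Replacing $Y$ by $\bar Y$ contributes $O((t/a)^n\delta_0/t)=O(t^s\log r)$. By a partition of unity, \eqref{eq:wallbal} extends to $ca\le t\le Cq$.

Let $p\in\partial\Omega$, let $O$ be as in Theorem \ref{thm:freeze}, and let $\pi_p$ be the orthogonal projection onto the tangent space at $p$. On $\partial\Omega\cap B(p,5q)$ define the chart
$$
\Psi(x)=\rho(p)^{1/n}O\pi_p(x-p),\qquad\mbox{and put }\ \ell=\rho(p)^{1/n}q .
$$
Then $\ell$ is comparable to $r/w$, the image of $\Psi$ contains the ball $B_{4\ell}$ of $\R^n$, and
\begin{equation}\label{eq:distort}
|\Psi(x)-\Psi(y)|=\rho(p)^{1/n}|x-y|\big(1+O(\ell^{-2})\big).
\end{equation}
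Let $\sigma_p=Y_p-f$ be the image of $\bar\sigma$, restricted to $B_{4\ell}$. There $f=1+O(1/\ell)$. A $t$-bump in $B_{4\ell}$, composed with $\Psi$ and cut off in the normal direction, is a bounded multiple of a $Cta$-bump in $\R^d$. So \eqref{eq:wallbal} shows that $\sigma_p$ and $Y_p-1$ are $C$-regular in $B_{4\ell}$.

\medskip\noindent{\bf Step 2: One cube.} Let $Q$ be as in Theorem \ref{thm:flat}. By parts 1, 3 and 4 of Lemma \ref{lem:cut} and by Theorem \ref{thm:flat},
$$
\ip{\sigma_p\one_Q}{\sigma_p}_{g_\ell}\ge-\xi_d|Q|-C\eps_\ell .
$$
By separation, $\ip{|\sigma_p|}{|\sigma_p|}_g\le C\ell^{n+1}$. So the distortion \eqref{eq:distort} changes the left side by only $O(\ell^{n-1})$. With $Q_{p,O}=\Psi^{-1}(Q)$ and $q_0=q/\sqrt n$, we obtain
\begin{equation}\label{eq:onecube}
\ip{\bar\sigma\one_{Q_{p,O}}}{\bar\sigma}_{g_q}\ge q_0^n\,\rho(p)^{1+\gamma}\Big(-\xi_d-C\,\frac wr\log^3r\Big).
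\end{equation}

\medskip\noindent{\bf Step 3: Sliding the cube.} Fix $x\in\partial\Omega$. For $p$ near $x$, the probability over $O$ that $x\in Q_{p,O}$ is a nonincreasing function of $|\pi_p(x-p)|$. The corresponding radial function on $\R^n$ has integral $q_0^n$. Up to factors $1+O(w^2/r^2)$, the length $|\pi_p(x-p)|$ equals $|\pi_x(p-x)|$, and $dS(p)$ is Lebesgue measure on the tangent space at $x$. Hence the probability has integral $q_0^n(1+O(w^2/r^2))$ with respect to $dS(p)$.

Now average \eqref{eq:onecube} over $O$, integrate over $p$ and divide by $q_0^n$. The right side becomes $-\xi_dI-O(\Er\log^3r)$. The left side becomes $H(X)$, with an error of at most
$$
Cw^2r^{-2}\ip{|\bar\sigma|}{|\bar\sigma|}_{g_q}\le Cw^2r^{-2}\cdot r^d\cdot rq\le C\Er.\qedhere
$$
\end{proof}

\subsection{Lower bounds}
In this subsection $\Y$ is a fixed regular stationary process in $\R^n$, and the constants may depend on it.

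\begin{theorem}\label{thm:lower}
We have $\log(\hat K/K)\ge-\beta W(\Y)I-C(\Er\log^3r+r^d\log r)$.
\end{theorem}

The first lemma below builds a layer from $\Y$. The second empties the hole.

\begin{lemma}\label{lem:build}
There are a $ca$-separated set $Y\subset\partial\Omega$ and a measure $0\le\omega_1\le\omega$ of mass $|Y|$ such that $F(Y-\omega_1)\le W(\Y)I+C\Er\log^3r$.
\end{lemma}

\begin{lemma}\label{lem:clear}
Let $b=Jw$, where $J$ is a large constant, and let $D=\{0\le\delta\le11b\}$. Let $X$ be good for $\mu$ and put $Z=X\cap\{\delta>10b\}$. There is a function $\nu$ with $0\le\nu\le C\one_D$ such that $\kappa_2=Z+\nu-\one_{\Sigma\setminus\Omega}$ is neutral, $g*\kappa_2$ is constant on $\{\delta<b\}$, and
$$
F(\kappa_2)\le F(X-\mu)+C(\Er+r^d).
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take $Y$ and $\omega_1$ from Lemma \ref{lem:build}, and let $\eta=r^{-A}$ for a large constant $A$. Move each point $y\in Y$ to any point of $B(y,\eta)\setminus\Omega$, and call the result $Y'$. Move the mass of $\omega-\omega_1$ along the outer normal by a distance uniform in $(0,\eta)$, and call the result $\omega'$. It has density at most $Cr/\eta$.

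The measures $\omega_1$, $\omega-\omega_1$ and $\omega'$ satisfy \eqref{eq:growth}. Moving their mass, or the point of evaluation, by $\eta$ changes their potentials by $O(r^d\eta^{1/d})$. This is seen by truncating $g$ at distance $\eta^{1/d}$. As $Y$ is $ca$-separated, we can fix $A$ so that the neutral charge $\kappa_3=Y'+\omega'-\omega$ satisfies $F(\kappa_3)\le F(Y-\omega_1)+1$ for every choice of $Y'$.

Let $X$ be good for $\mu$, and take $Z,\nu,\kappa_2$ from Lemma \ref{lem:clear}. Then $\kappa_2+\kappa_3=Z+Y'+(\nu+\omega')-\hat\mu$. The potential of $\kappa_2$ is constant on the support of $\kappa_3$, so
$$
F(\kappa_2+\kappa_3)=F(\kappa_2)+F(\kappa_3)\le F(X-\mu)+W(\Y)I+C(\Er\log^3r+r^d).
$$
Put $m=N-|Z|$. By \eqref{eq:disc}, $m+Z(D)\le X(B_r)\le Cr^d$. The function $\nu+\omega'$ has integer mass $m-|Y|$. Apply Lemma \ref{lem:basic} to it, and integrate over $Y'$. All the factorials and powers of $\eta$ together cost at most $e^{Cr^d\log r}$. Hence
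$$
\hat\Phi(Z):=\frac1{m!}\int_{D^m}e^{-\beta F(Z+X'-\hat\mu)}dX'\ge e^{-\beta W(\Y)I-C(\Er\log^3r+r^d\log r)}\,e^{-\beta F(X-\mu)} .
$$
Integrate over good $X$ with respect to $\Pi$. The integral of $e^{-\beta F(X-\mu)}$ is at least $K/2$. On the left, the points of $X\setminus Z$ contribute a factor of at most $e^{|B_r|}$. The remaining integral over $Z$ is at most $2^{Cr^d}\hat K$, because a configuration with at most $Cr^d$ points in $D$ can be written as $Z+X'$ in at most $2^{Cr^d}$ ways. The theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:build}]
Let $\{p_i\}$ be a maximal $w$-separated subset of $\partial\Omega$. Let $V_i$ be the Voronoi cell of $p_i$ in $\R^d$, intersected with $\overline B(p_i,w)$. These convex sets cover $\partial\Omega$, have disjoint interiors, and satisfy $V_i\supset B(p_i,w/2)$.

Intersect $V_i$ with the tangent plane at $p_i$, and shrink the section about $p_i$ by the factor $1-Cw/r$. Call the result $E_i$. Lift it to $\partial\Omega$ by inverting the orthogonal projection. The lift moves points by $O(w^2/r)=O(a)$. So, by convexity, if $C$ is large then the lift of $E_i$ lies in $V_i$, at distance at least $a$ from $\partial V_i$. In the same way, the projection of $\partial\Omega\cap V_i$ lies in the section enlarged by a factor $1+O(w/r)$. Consequently
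\begin{equation}\label{eq:cells}
\sum_i\rho(p_i)^{1+\gamma}|E_i|=I\big(1+O(w/r)\big),
\end{equation}
where $|E_i|$ is the $n$-dimensional volume.

Let $\rho_i=\rho(p_i)(1-C'\frac wr\log r)$. In the tangent planes take independent copies of $\Y$, scaled to have intensities $\rho_i$. Let $Y_i$ be the set of points of the $i$-th copy in $E_i$, and put
$$
\sigma_i=Y_i-\frac{|Y_i|}{|E_i|}\one_{E_i}.
$$
This charge is neutral, and $\E\sigma_i=0$ by stationarity. Apply Section \ref{sec:flat} to the rescaled cell, with $\ell$ comparable to $r/w$. Part 1 of Lemma \ref{lem:cut} gives $|Y_i|/|E_i|=\rho_i(1+O(\frac wr\log r))$ almost surely. So if $C'$ is large, the lifted background is at most $\omega$. Part 4 of that lemma and Theorem \ref{thm:flat} give
$$
\E F(\sigma_i)=\rho_i^{1+\gamma}|E_i|\Big(W(\Y)+O\Big(\frac wr\log^3r\Big)\Big).
$$
Lifting changes distances by a factor $1+O(\ell^{-2})$. As in the derivation of \eqref{eq:onecube}, the same formula therefore holds for the lifted charge.

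Let $Y-\omega_1$ be the sum of the lifted charges. They are independent and centred, so their interactions have mean zero. By \eqref{eq:cells}, $\E F(Y-\omega_1)=W(\Y)I+O(\Er\log^3r)$. Some realization has energy at most the mean.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clear}]
Write $X=X_1+X_2+Z$, where $X_2=X\cap\{|\delta|\le10b\}$. By \eqref{eq:disc} we have $|X_1|\le Cr^d$ and $X_2*\theta_b\le C$. Hence $|X_2|\le Cr^nb$. Put $\kappa=X_1+X_2*\theta_b+Z-\mu$. By Lemma \ref{lem:basic},
$$
F(\kappa)\le F(X-\mu)+Cr^nb^3 .
$$

On $\{|\delta|<5b\}$, Newton's theorem gives $g*\kappa=h*\theta_b-(g-g*\theta_b)*\mu$, and the last term is constant there. So we can add a constant to $g*\kappa$ and obtain a function $u$ which equals $v*\theta_b$ on this set. By Lemma \ref{lem:potential}, $|\nabla^ju|\le Cw^2b^{-j}$ there for $j\le2$, with $C$ independent of $J$.

Let $\chi$ be a smooth function of $\delta/b$, equal to $1$ for $\delta\le b$ and to $0$ for $\delta\ge2b$. Define
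$$
\kappa_1=-c_d^{-1}\Delta(\chi u),\qquad\kappa_2=\kappa-\kappa_1=-c_d^{-1}\Delta((1-\chi)u).
$$
Both charges are neutral, and $g*\kappa_1=\chi u$. On $\{\delta<b\}$, the potential $g*\kappa_2$ is constant and $\kappa_2=0$. On $\{\delta>2b\}$ we have $\kappa_2=\kappa$. In between, $|\kappa_2|\le CJ^{-2}$. Fix $J$ so that this is at most one. Then $\kappa_2$ has the required form.

The charge $\kappa_1$ is $X_1$ plus a bounded density, so $F(\kappa_1)\ge-Cr^d$ by Lemma \ref{lem:basic}. The interaction of the two charges is $\int\chi u\,d\kappa_2=O(\Er)$. Hence $F(\kappa_2)\le F(\kappa)+C(\Er+r^d)$.
\end{proof}

\section{Freezing of the boundary layer}\label{sec:freeze}
In this section we complete the proofs. Theorem \ref{thm:lower} has a rate only for a fixed $\Y$, and the infimum defining $\xi_d$ is not known to be attained by a periodic set in general. We therefore prove Theorem \ref{thm:freeze} first. It supplies a regular minimizer.

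A discrete set $P\subset\R^n$ has density one if $|P\cap B_t|/|B_t|\to1$. A lattice $\Lambda$ of covolume one is {\it universally optimal} if, for every such $P$ and every $\alpha>0$,
\begin{equation}\label{eq:univ}
\liminf_{t\to\infty}\frac1{|P\cap B_t|}\sum_{x\ne y\in P\cap B_t}e^{-\alpha|x-y|^2}\ge\sum_{x\in\Lambda\setminus\{0\}}e^{-\alpha|x|^2}=\Theta_\Lambda(\alpha).
\end{equation}

\begin{fact}[Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}]\label{ft:univ}
The $E_8$ lattice and the Leech lattice are universally optimal.
\end{fact}

\begin{fact}[see \cite{CS}]\label{ft:unique}
Up to isometry, $E_8$ is the only even unimodular lattice in $\R^8$. The Leech lattice is the only one in $\R^{24}$ with no vector of squared length $2$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:freeze}]
{\bf Step 1: The energy of the layer.} Note that $\Er\log^3r+r^d\log r=o(I)$. Applying Theorem \ref{thm:lower} to nearly optimal periodic sets gives $\log(\hat K/K)\ge(\beta\xi_d-o(1))I$. Insert this in \eqref{eq:upper} with $H_0=(-\xi_d+\eps)I$, where $\eps>0$. Together with Lemmas \ref{lem:potential} and \ref{lem:layer}, this shows that
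\begin{equation}\label{eq:conc}
H(X)/I\to-\xi_d\quad\mbox{in $\hat\P$-probability.}
\end{equation}
Since the good event has probability tending to one, we condition on it from now on.

\medskip\noindent{\bf Step 2: Limits are regular and stationary.} We have $\delta_0/a\to0$ and $q/a\to\infty$. So, in any fixed ball, $\Y_{r,N}$ is obtained from the set $Y_p$ in the proof of Lemma \ref{lem:layer} by moving each point by $o(1)$. That proof shows that $Y_p-1$ is $C$-regular in $B_{4\ell}$, where $\ell\to\infty$. Separation gives tightness. Both conditions in the definition of regularity pass to vague limits.

Let $\Y$ be a limit along a subsequence. Its law is invariant under orthogonal maps of $\R^n$ by construction. To see that it is stationary, cover $\partial U$, up to a null set, by finitely many disjoint patches carrying $C^1$ frame fields. Realize $O$ as this frame followed by an independent uniform orthogonal map. For fixed $z\in\R^n$, the map $p\mapsto p'=\Psi^{-1}(z)$ moves points by $O(a)$ and has Jacobian $1+o(1)$ inside each patch. So it changes the law of $p$ by $o(1)$ in total variation. The chart at $p'$ is $\Psi-z+o(1)$ on bounded sets. Hence $\Y-z$ has the law of $\Y$.

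\medskip\noindent{\bf Step 3: The energy of a limit.} Fix a large $t$. For $ta\le t'\le q$, use \eqref{eq:wallbal} in each variable, as in \eqref{eq:bilinear}. The boundary is covered by $O((r/t')^n)$ balls of radius $t'$, so
$$
|\ip{\bar\sigma}{\bar\sigma}_{k_{t'}}|\le C(r/t')^nw^4t'^{\,s}+Cr^dt'^{-s}\le CIa/t'.
$$
Integrating against $dt'/t'$ gives $H(X)=\ip{\bar\sigma}{\bar\sigma}_{g_{ta}}+O(I/t)$. In particular $H(X)/I$ is bounded, and \eqref{eq:conc} also holds in the mean.

Let $\phi=t^{-n}\phi_1(\cdot/t)$, where $\phi_1$ is a fixed smooth radial probability density on $\R^n$ with compact support. Uniformly in $x\in\partial\Omega$ we have $\int\rho(p)\phi(\Psi(x))\,dS(p)=1+o(1)$. Put $t_p=ta\rho(p)^{1/n}$, which is comparable to $t$. Since $p$ has density $\rho^{1+\gamma}/I$, scaling and \eqref{eq:distort} give
$$
I^{-1}\E\ip{\bar\sigma}{\bar\sigma}_{g_{ta}}=\E\ip{\phi\sigma_p}{\sigma_p}_{g_{t_p}}+o(1).
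$$
As $\sigma_p$ is balanced, replacing $g_{t_p}$ by $g_t$ changes the right side by $O(1/t)$. Replacing $\sigma_p$ by $Y_p-1$ changes it by $o(1)$. The functional $Y\mapsto\ip{\phi(Y-1)}{Y-1}_{g_t}$ is bounded and continuous on $c$-separated configurations. So \eqref{eq:stat} and \eqref{eq:conc} give $-\xi_d=W_\Y[g_t]+O(1/t)$. Let $t\to\infty$ and use Lemma \ref{lem:tail}. We obtain $W(\Y)=-\xi_d$, which proves the first part.

\medskip\noindent{\bf Step 4: The distances in a limit.} Let $\Lambda$ be one of the three lattices in the theorem. It is universally optimal, by Fact \ref{ft:univ} or by hypothesis. By \eqref{eq:univ} and Fatou's lemma, $\Theta_{\Y'}\ge\Theta_\Lambda$ for every regular stationary process $\Y'$. Applied to periodic sets, this gives $\xi_d=-W(\Lambda)=-\frac12\zeta_\Lambda(s)$.

For the limit $\Y$ we have $W(\Y)=W(\Lambda)$. By \eqref{eq:W} and continuity, $\Theta_\Y(\alpha)=\Theta_\Lambda(\alpha)$ for all $\alpha>0$. These are the Laplace transforms of the mean counting measures of squared distances, so the two measures agree. In particular, almost surely every distance between points of $\Y$ is the length of a vector of $\Lambda$.

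\medskip\noindent{\bf Step 5: Identifying the lattice.} Let $n=8$ or $24$, and translate a realization of $\Y$ so that it contains $0$. All squared distances are even integers, so all inner products are integers. The set $\Y$ spans $\R^n$, and therefore generates an even integral lattice $\Lambda'$. The covolume of $\Lambda'$ is the square root of a positive integer. Since $\Y$ has density one, $\Lambda'$ is unimodular and $\Y$ has full density in it. Hence every vector of $\Lambda'$ is a difference of two points of $\Y$. For $n=24$ this excludes vectors of squared length $2$. By Fact \ref{ft:unique}, $\Lambda'$ is isometric to $\Lambda$.

It follows that $\sum_{y\in\Y,\,y\ne x}e^{-|x-y|^2}\le\Theta_\Lambda(1)$ for every $x\in\Y$, with strict inequality if $\Y\ne\Lambda'$. Since $\Theta_\Y(1)=\Theta_\Lambda(1)$, we have $\Y=\Lambda'$ almost surely.

Now let $n=2$. No distance in $\Y$ is smaller than the minimal distance of $\Lambda$. So each point has at most six neighbours at that distance. The mean number is six, so almost surely every point is the centre of a regular hexagon of neighbours. Thus $\Y$ contains a congruent copy of $\Lambda$, and there is no room for a further point.

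In all three cases the law of $\Y$ is invariant under the Euclidean group and is carried by the congruent copies of $\Lambda$. These copies form a single orbit, which has only one invariant probability measure. So all subsequential limits agree, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Steps 2 and 3 above produce a regular stationary process $\Y$ with $W(\Y)=-\xi_d$. Fix one, and use it in Theorem \ref{thm:lower}. Together with Theorem \ref{thm:upper}, this gives
$$
-C(\Er\log^3r+r^d\log r)\le\log\frac{\hat K}K-\beta\xi_dI\le C\Er\log^3r-|U|r^d\log r .
$$
The expansion now follows from \eqref{eq:split} and \eqref{eq:scales}. If $d=3$, then $\Er=r^{11/4}$, so both bounds are negative and have order $r^3\log r$.
\end{proof}

\end{document}
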